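\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ball}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\bS}{\mathbf S}
\newcommand{\1}{\mathbf 1}
\renewcommand{\refname}{Bibliography}

\begin{document}

\begin{center}
{\LARGE\bf The level sets of planar Brownian motion\\[2mm] and other critical Gaussian fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}{\small {\bf Abstract:}
We determine which sets occur as the set of times at which planar Brownian motion visits a point. Almost surely, a nonempty compact set $K\subset\R$ is mapped onto such a level set by an increasing bi-H\"older map if and only if it can be covered by $O(\log(1/\eps))$ intervals of length $\eps$. The analogous classification holds for fractional Brownian motion, the stochastic heat equation and other Gaussian fields in their critical dimension. We also characterise the compact sets that contain points of infinite multiplicity, and find the sharp threshold for a Brownian level set to contain a bi-Lipschitz copy of a given set.}
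\end{quote}
\medskip

{\footnotesize{\bf MSC classification (2020):} 60J65, 60G15, 60G17, 28A78.}

\section{Introduction and statement of main results}

A planar Brownian motion $B=(B_t\colon t\ge0)$ almost surely does not visit a given point at any positive time. Nevertheless, Dvoretzky, Erd\H{o}s and Kakutani~(1958) discovered that some of its level sets $B^{-1}(x)=\{t\ge0\colon B_t=x\}$ are uncountable. What can these exceptional sets look like?

Their shape and their size have been studied separately. Le Gall~(1987) proved that, for each fixed totally disconnected compact set $K\subset\R$, some level set almost surely has the order type of~$K$. This says nothing about distances, and the null set depends on~$K$. As to size, all level sets have dimension zero by Kaufman~(1969), and Taylor~(1986) asked in his Problem~5 for which gauge functions~$\phi$ they all have zero Hausdorff measure~$\mathcal H^\phi$. After first bounds by Perkins and Taylor~(1987), the critical power of the logarithm was found by Cammarota and M\"orters~(2012), who used the measures of Bass, Burdzy and Khoshnevisan~(1994) on points of infinite multiplicity. Zhao and Zhao~(2026) recently completed the solution of Taylor's problem: the condition is $\liminf_{\eps\downarrow0}\phi(\eps)\log(1/\eps)=0$.

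In this paper we describe the level sets themselves. Let $N(K,\eps)$ be the least number of sets of diameter at most~$\eps$ that cover a compact metric space~$K$. We call $K$ \emph{sparse} if
$$N(K,\eps)=O\big(\log(1/\eps)\big)\qquad\mbox{as }\eps\downarrow0.$$
A bijection is \emph{bi-H\"older} if both it and its inverse are H\"older continuous with some positive exponent. Such maps preserve sparseness.

\begin{theorem}\label{main}
Almost surely, for every nonempty compact set $K\subset\R$ the following are equivalent.
\begin{enumerate}
\item[(a)] There are a point $x\in\R^2$ and an increasing bi-H\"older bijection from $K$ onto $B^{-1}(x)$.
\item[(b)] $K$ is sparse.
\end{enumerate}
\end{theorem}

Thus size is the only obstruction. Note that the copy of $K$ is an entire level set, and that a single null set serves for all~$K$.

Our proof does not use the Markov property, and it applies to a large class of Gaussian fields. Let $\xi$ be a centred real Gaussian process on a set $T$, with $\xi(o)=0$ for some $o\in T$. Assume that $\rho(s,t)=\|\xi(s)-\xi(t)\|_2$ is a metric whose closed balls $\ball(t,r)$ are compact. For $S\subset T$ let $\I(S)$ be the closed span in $L^2$ of the increments $\xi(s)-\xi(s')$ with $s,s'\in S$. Let $X\colon T\to\R^d$ consist of $d$ independent copies of~$\xi$. We call $X$ a \emph{critical field} if there are a Borel measure $\lambda$ on $T$ and constants $C$ and $0<\gamma\le1$ such that, for all $t\in T$ and $0<r\le R\le1$,
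\begin{enumerate}
\item[(C1)] $C^{-1}r^d\le\lambda(\ball(t,r))\le Cr^d$;
\item[(C2)] every element of $\I(\ball(t,r))$ has correlation at most $C(r/R)^\gamma$ with every element of $\I(\{t\}\cup\{s\colon\rho(s,t)\ge R\})$.
\end{enumerate}
We always take the continuous version of $X$, which exists by (C1). In Section~2 we check that the following are critical fields:
\begin{itemize}
\item planar Brownian motion;
\item fractional Brownian motion from $\R^n$ to $\R^d$ with Hurst index $n/d<1$;
\item the stationary pinned string of Mueller and Tribe~(2002) with values in $\R^6$, which solves the heat equation on the line driven by additive space-time white noise.
\end{itemize}
The last two fields only just fail to hit points, see Talagrand~(1998), Mueller and Tribe~(2002) and, for more general results, Hakiki, Lee and Xiao~(2026). To our knowledge, even the existence of points of infinite multiplicity was not known for them, outside the Brownian case.

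Theorem~\ref{main} is a special case of the following lower and upper bound.

\begin{theorem}\label{lower}
Let $X$ be a critical field. Almost surely, for every nonempty sparse compact metric space $K$ there are a point $x\in\R^d$ and a bi-H\"older bijection from $K$ onto $X^{-1}(x)$. If $K$ and $T$ are subsets of $\R$ and the balls of $T$ are intervals, the bijection can be chosen increasing.
\end{theorem}

We prove this in Section~3. Constructions by nested returns go back to Dvoretzky, Erd\H{o}s and Kakutani~(1958), intersection local times were used for this purpose by Le Gall~(1987), and Zhao and Zhao~(2026) use a binary tree with the same scales $\exp(-A2^j)$ as ours. The new ingredient is an $L^2$ estimate that is strong enough for chaining over all trees at once, and that also allows us to exclude all unwanted visits.

\begin{theorem}\label{upper}
Let $X$ be a critical field. Almost surely, for every compact $D\subset T$,
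$$\sup_{x\in\R^d}N\big(X^{-1}(x)\cap D,\eps\big)=O\big(\log(1/\eps)\big).$$
\end{theorem}

For Brownian motion this is contained in Section~3 of Cammarota and M\"orters~(2012), where it is derived from the strong Markov property. Section~4 gives a proof for critical fields. The two bounds have the following consequences, proved in Section~5. A gauge function is a right-continuous increasing function $\phi$ with $\phi(0+)=0$.

\begin{cor}\label{cor}
Let $X$ be a critical field. Almost surely, the following statements hold, simultaneously for all gauge functions~$\phi$.
\begin{enumerate}
\item[(a)] All level sets have zero $\phi$-Hausdorff measure if and only if $\liminf_{\eps\downarrow0}\phi(\eps)\log(1/\eps)=0$.
\item[(b)] All level sets have zero $\phi$-packing measure if $\int_{0+}\phi(\eps)\,d\eps/\eps<\infty$. Otherwise some level set has infinite $\phi$-packing measure.
\item[(c)] Every nonempty totally disconnected compact subset of $\R$ is homeomorphic to a level set. For Brownian motion the homeomorphism can be chosen increasing.
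\end{enumerate}
\end{cor}

Part (a) solves Taylor's problem for all critical fields; its Brownian case is the theorem of Zhao and Zhao. Part~(b) solves the corresponding problem for packing measure, and part~(c) is Le Gall's theorem for all sets simultaneously.

Next we ask where points of infinite multiplicity can be found. A compact planar set contains a $k$-multiple point of Brownian motion with positive probability exactly when it has positive capacity for the kernel $|\log|x-y||^k$. This is due to Kakutani~(1944) for $k=1$, and to Evans~(1987), Tongring~(1988) and Fitzsimmons and Salisbury~(1989) in general. Landry, Lee and Pearcy~(2020) proved sufficiency for fractional Brownian motion. In Section~6 we settle the case of infinite multiplicity.

\begin{theorem}\label{polar}
Let $X$ be a critical field and let $E\subset\R^d$ be compact. If $E$ carries a probability measure $\mu$ with
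\begin{equation}\label{energy}
\iint\big|\log|x-y|\big|^k\,\mu(dx)\,\mu(dy)<\infty\qquad\mbox{for every }k\ge1,
\end{equation}
then with positive probability $X^{-1}(x)$ is uncountable for some $x\in E$. If there is no such measure, then almost surely $X^{-1}(x)$ is finite for every $x\in E$.
\end{theorem}

Finally, H\"older maps cannot be replaced by Lipschitz maps in Theorem~\ref{main}. The threshold then moves, and it has a sharp constant. This is proved in Section~7.

\begin{theorem}\label{lip}
Fix a nonempty compact set $K\subset\R$ and let
$$\kappa=\limsup_{\eps\downarrow0}N(K,\eps)\,\frac{\log\log(1/\eps)}{\log(1/\eps)}.$$
If $\kappa<1$, then almost surely some level set of $B$ contains the image of $K$ under an increasing bi-Lipschitz map. If $\kappa>1$, then almost surely none does.
\end{theorem}

For example, $\{0\}\cup\{(k!)^{-a}\colon k\ge1\}$ has such a copy if $a>1$, and has none if $0<a<1$.

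\section{Critical fields}

We write $c,C$ for positive constants that may change from line to line, and $\asymp$ for equality up to such constants. A set is \emph{$\delta$-separated} if its points have mutual distances at least~$\delta$. By \emph{conditioning on $S$} we mean conditioning on the increments $X(s)-X(s')$ with $s,s'\in S$. Conditioning on $S$ and on $S'$ does not reveal the increments between the two sets. From (C1),
\begin{equation}\label{int}
\int_{\ball(t,R)}(\rho(u,t)\vee\delta)^{-d}\,\lambda(du)\asymp1+\log(R/\delta)\qquad\mbox{for }0<\delta\le R\le1.
\end{equation}
We use three classical facts about Gaussian variables.
\begin{enumerate}
\item[(G1)] By (C1) and Dudley's entropy bound, each moment of $r^{-1}\operatorname{diam}X(\ball(t,r))$ is bounded uniformly in $t\in T$ and $r\le\frac12$.
\item[(G2)] If all correlations between two subspaces of a Gaussian space are at most $\theta$, the same holds for square integrable functions of these subspaces, see Kolmogorov and Rozanov~(1960).
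\item[(G3)] By Fischer's determinant inequality, the density at zero of a nondegenerate centred Gaussian vector is at least the product of the densities at zero of its blocks.
\end{enumerate}
Fix $L\ge3$ so large that the bound in (C2) is at most $\frac12$ when $R\ge Lr$. The first lemma is a form of the strong local nondeterminism of Pitt~(1978).

\begin{lemma}\label{lnd}
Let $0<r\le1$, $\rho(t,S)\ge r$ and $s\in S$. Conditionally on $S$ and on $\ball(t,r/L)$, each coordinate of $X(t)-X(s)$ has variance at least $cr^2$. In particular, this vector has conditional density at most $Cr^{-d}$.
\end{lemma}

\begin{proof}
By (C1) there is $u$ with $cr\le\rho(u,t)\le r/(2L)$, and then $\rho(u,S)\ge r/2$. Any $v\in\xi(t)-\xi(s)+\I(S)$ is the sum of $\xi(t)-\xi(u)$ and an element of $\I(S\cup\{u\})$. Hence (C2) at $u$ gives $\|v\|_2\ge\rho(u,t)/2$. As $v\in\I(S\cup\{t\})$, (C2) at $t$ shows that its distance from $\I(\ball(t,r/L))$ is at least $\|v\|_2/2$.
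\end{proof}

For a finite set $S=\{s_0,\dots,s_k\}$ let $p(S)$ be the density at zero of $(X(s_i)-X(s_0))_{1\le i\le k}$, with $p(S)=1$ if $k=0$. The increments along any spanning tree of $S$ give the same value. By Lemma~\ref{lnd},
\begin{equation}\label{add}
p(S\cup\{t\})\asymp\rho(t,S)^{-d}\,p(S)\qquad\mbox{if }0<\rho(t,S)\le1.
\end{equation}
For disjoint $S,S'$ let $p(S,S')$ be the joint density at zero of the two vectors that define $p(S)$ and $p(S')$. Conditionally on $S$ and on $S'$, all increments between the two sets have the same covariance matrix $\sigma^2\,\mathrm{Id}$, and
\begin{equation}\label{join}
p(S\cup S')=(2\pi\sigma^2)^{-d/2}\,p(S,S'),\qquad\sigma\le\rho(S,S').
\end{equation}

The next lemma covers our examples.

\begin{lemma}\label{examples}
Let $\alpha_1,\dots,\alpha_n>1$ have sum $d$ and write $a\circ t=(a^{\alpha_1}t_1,\dots,a^{\alpha_n}t_n)$. Let $T=\R^n$ and $\rho(s,t)^2=v(t-s)$, where $v(t)=\int|e^{it\cdot z}-1|^2w(z)\,dz$. Suppose that, away from the origin, $v$ is smooth and $w$ is continuous and positive with $w(a\circ z)=a^{-d-2}w(z)$ for $a>0$. Then $X$ is a critical field.
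\end{lemma}

\begin{proof}
We have $v(a\circ t)=a^2v(t)$, so balls are compact and Lebesgue measure satisfies (C1). For a finitely supported signed measure $\nu$ of total mass zero let $\xi(\nu)=\int\xi\,d\nu$, so that $\|\xi(\nu)\|_2^2=\int|\hat\nu|^2w$. As $1/w$ is bounded by a polynomial, Fourier inversion, the Cauchy--Schwarz inequality and scaling give an integer $q$ such that
\begin{equation}\label{cm}
\Big|\int g(a^{-1}\circ u)\,\nu(du)\Big|\le Ca^{-1}\|g\|_{C^q}\|\xi(\nu)\|_2
\end{equation}
for all $a>0$ and all smooth $g$ supported in $\ball(0,2)$.

By translation and scaling it suffices to prove the bound in (C2) for $t=0$, $r=1$ and large~$R$. Let $\mu,\nu$ be measures as above, carried by $\ball(0,1)$ and $\{0\}\cup\{u\colon\rho(u,0)\ge R\}$ respectively, with $\|\xi(\mu)\|_2=\|\xi(\nu)\|_2=1$. Then
$$\E\,\xi(\mu)\xi(\nu)=-\tfrac12\int f\,d\nu,\qquad\mbox{where }f(u)=\int v(u-s)\,\mu(ds).$$
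Let $\alpha=\min_i\alpha_i$ and write $f(a\circ u)=a^2\int[v(u-a^{-1}\circ s)-v(u)]\,\mu(ds)$. For large $a$, the bracket and each of its derivatives in $(u,s)$ are $O(a^{-\alpha})$, uniformly for $s\in\ball(0,2)$ and $u$ in the annulus $\frac12\le\rho(u,0)\le2$. Cutting off in $s$ and applying \eqref{cm} to $\mu$ shows that $u\mapsto f(a\circ u)$ has $C^q$-norm at most $Ca^{2-\alpha}$ on this annulus. Since $|f(u)-f(0)|\le2\rho(u,0)$, also $|f(0)|\le C$.

Let $\psi$ be smooth, equal to one on $\ball(0,\frac12)$ and to zero where $\rho(\cdot,0)\ge1$. On the support of~$\nu$,
$$f(u)=f(0)\,\psi(R^{-1}\circ u)+\sum_{a=R,2R,4R,\dots}f(u)\big[\psi((2a)^{-1}\circ u)-\psi(a^{-1}\circ u)\big].$$
Applying \eqref{cm} to each term gives $|\int f\,d\nu|\le C(R^{-1}+R^{1-\alpha})$.
\end{proof}

For fractional Brownian motion take $\alpha_i=d/n$, $v(t)=|t|^{2n/d}$ and $w(z)=c|z|^{-n-2n/d}$. For the string take $(\alpha_1,\alpha_2)=(4,2)$ and $w(z)=c/(z_1^2+z_2^4)$. Then $v(t)=c\,\E|t_2+\sqrt{2|t_1|}\,\zeta|$ with $\zeta$ standard normal, which is smooth away from the origin. Both conditions persist when $T$ is restricted to the half-space $t_1\ge0$.

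\section{Proof of the lower bound}

By a \emph{tree} we mean a rooted ordered tree in which every vertex has a child and generation $j$ has $b_j\le2^j$ vertices. The offspring numbers in generation $j-1$ form a composition of an integer not exceeding $2^j$. Hence there are at most $4^{2^j}$ possibilities for a tree up to generation~$j$.

Two rays \emph{split at $j$} if $j$ is the first generation in which they differ. A tree \emph{represents} a metric space if its rays correspond bijectively to the points, in such a way that rays splitting at $j$ have distance between $c\exp(-C2^j)$ and $C\exp(-c2^j)$, for some $c,C>0$. If two spaces are represented by the same tree, the resulting bijection between them is bi-H\"older.

\begin{lemma}\label{tree}
Every nonempty sparse space $K$ is represented by a tree. If $K\subset\R$, the representation can be chosen to preserve order.
\end{lemma}

\begin{proof}
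Let $\delta_j=\exp(-a2^j)$. Put two points in the same class of generation $j$ if they are joined by a finite chain in $K$ with steps at most $\delta_j$. If $a$ is small, then for all $j$ from some $j_0\ge1$ onwards there are at most $N(K,\delta_j)\le2^j$ classes, each of diameter at most $2^{j+1}\delta_j\le\delta_j^{1/2}$. For $j<j_0$ let $K$ be the only class. The classes are compact and nested, and distinct classes of generation $j$ have distance at least $\delta_j$. So they form the required tree. If $K\subset\R$, they are intersections of $K$ with intervals and inherit its order.
\end{proof}

Fix a tree and a ball $D\subset T$ of radius at most $\frac14$, and let
$$\eps_j=\exp(-A2^j)\qquad\mbox{for }j\ge0.$$
We assume throughout that $A$ is large enough, depending only on the field and on~$D$. In the rest of this section \emph{the constants $c,C$ do not depend on $A$, on $j$ or on the tree}.

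For $j\ge1$ and $1\le k\le2^j$ let $\Omega_j(t,k)$ be the set of all $(u_1,\dots,u_k)\in\ball(t,\eps_j)^k$ such that $t,u_1,\dots,u_k$ have mutual distances at least $\eps_j^{3/2}$, and put
$$W_j(t,k)=\int_{\Omega_j(t,k)}p(\{t,u_1,\dots,u_k\})\,d\lambda^k.$$
A lower bound for this number is given in Lemma~\ref{norm}. A \emph{configuration} $\bS$ of depth $j$ consists of sets $S_0\subset\dots\subset S_j$, where the points of $S_i$ are assigned to the vertices of generation~$i$. We construct the configurations together with a measure $\Lambda_j$ on them.
\begin{enumerate}
\item Let $S_0=\{s_0\}$, where $s_0\in D$ is distributed according to $\lambda/\lambda(D)$.
\item If $t\in S_{i-1}$ is assigned to a vertex with $k+1$ children, \emph{attach} to $t$ a tuple $(u_1,\dots,u_k)\in\Omega_i(t,k)$, chosen according to the measure $\lambda^k/W_i(t,k)$. If $k=0$, attach nothing. Assign the points of the \emph{cluster} $\{t,u_1,\dots,u_k\}$ to the children, in increasing order if $T\subset\R$ and as listed otherwise. The clusters together form~$S_i$.
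\end{enumerate}
By induction, $S_j$ is $\eps_j^{3/2}$-separated, and each point of a later generation lies within $2\eps_{j+1}$ of its ancestor in~$S_j$. In a configuration of infinite depth the points along each ray therefore converge. The limits form the compact set $S_\infty=\overline{\bigcup_jS_j}$, and rays splitting at $j$ have limits at distance between $\eps_j^{3/2}/2$ and $4\eps_j$. Thus the tree represents $S_\infty$. The representation preserves order if $T\subset\R$ and balls are intervals, since different clusters lie in disjoint balls.

It remains to find, for all trees at once, configurations for which $S_\infty$ is a level set. For $\eta>0$ let $\chi_\eta$ be the uniform probability density on $\{x\in\R^d\colon|x|\le\eta\}$. Define
$$\Pi_j(\bS)=\prod\chi_\eta\big(X(u)-X(t)\big),\qquad Z_j(F)=\int F(\bS)\,\Pi_j(\bS)\,\Lambda_j(d\bS),$$
where the product runs over all pairs in $S_j$ such that $u$ was attached to~$t$. So $Z_j$ is an approximate self-intersection local time, and $Z_0(1)=1$. A function $F$ of configurations of depth $j$ is also regarded as a function of deeper configurations. Our key estimate says that adding a generation hardly changes $Z_j(F)$.

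\begin{prop}\label{key}
For every tree and every $j\ge0$ the following hold.
\begin{enumerate}
\item[(a)] $1\le\int p(S_j)\,d\Lambda_j\le2$.
\item[(b)] Let $Q\subset T$ be compact, possibly empty. Let $F$, with values in $[0,1]$, be a measurable function of a configuration of depth $j$ and of the increments of $X$ on $Q\cup S_0$. Suppose that $F$ vanishes if $\rho(S_j,Q)<\eps_j^{3/2}$. Then, with $C$ independent of $Q$ and $F$,
$$\limsup_{\eta\downarrow0}\E\big[(Z_{j+1}(F)-Z_j(F))^2\big]\le C\eps_j^{\gamma/2}.$$
\end{enumerate}
\end{prop}

We first derive the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{lower}]
\emph{Step 1: unwanted visits.} List the balls with centre in a countable dense subset of $T$ and radius in $\{1/(lL)\colon l=1,2,\dots\}$ as $Q_i=\ball(q_i,r_i)$, $i\ge1$, with enough repetitions to ensure $r_i\ge\eps_i$. Let $F_0=1$ and, for $i\ge1$ and $\delta_i>0$,
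$$F_i=\1\big\{\rho(q_i,S_i)\ge Lr_i,\ \operatorname{dist}(X(s_0),X(Q_i))\le\delta_i\big\}.$$
If $F_i=1$ and $j\ge i$, then $\rho(S_j,Q_i)\ge2r_i-2\eps_{i+1}\ge\eps_i$. So Proposition~\ref{key}(b) applies to $F_i$ at every depth $j\ge i$.

Let $V_i$ be the volume of the $\delta_i$-neighbourhood of $X(Q_i)$, which is a function of the increments on~$Q_i$. Suppose that $\rho(q_i,S_i)\ge Lr_i$. Conditioning on $S_i$ and on $Q_i$, and applying Lemma~\ref{lnd} to $X(q_i)-X(s_0)$, gives $\E[F_i\Pi_i]\le Cr_i^{-d}\,\E[V_i\Pi_i]$. The spaces $\I(S_i)$ and $\I(Q_i)$ have correlation at most $\frac12$, so conditionally on $Q_i$ the expectation of $\Pi_i$ is at most $2^{d2^i}p(S_i)$. Hence
$$\E Z_i(F_i)\le Cr_i^{-d}\,2^{d2^i}\,\E V_i.$$
By Lemma~\ref{sausage}, whose proof does not use this section, $\E V_i\to0$ as $\delta_i\downarrow0$. We fix $\delta_i$ so that $\E Z_i(F_i)\le\eps_i$ for all trees and all~$\eta$.

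\emph{Step 2: chaining.} Fix $J\ge1$. There are finitely many trees up to generation $J$. So we can choose $\eta\le1/J$ such that the bound in Proposition~\ref{key}(b), with $2C$ in place of $C$, holds at this value of $\eta$ for all trees and all $F_i$ with $0\le i\le j<J$. Let
$$M_J=\max\Big\{|Z_J(1)-1|+\sum_{i=1}^JZ_J(F_i)\Big\},$$
the maximum being over all trees. Write $Z_J(F_i)$ as $Z_i(F_i)$ plus a telescoping sum, and bound the maximum of each term by a sum over the trees up to the generation on which it depends. This gives
$$\E M_J\le C\sum_{j\ge0}(j+1)\,4^{2^{j+1}}\eps_j^{\gamma/4}+\sum_{i\ge1}4^{2^i}\eps_i=:\beta(A),$$
and $\beta(A)\to0$ as $A\to\infty$. With probability at least $1-\beta(A)$ we therefore have $M_J<1$ for infinitely many~$J$.

\emph{Step 3: passage to the limit.} On this event, take any tree. Whenever $M_J<1$ we have $\int(1-\sum_{i=1}^JF_i)\,\Pi_J\,d\Lambda_J>0$. Hence some configuration of depth $J$ satisfies $\Pi_J>0$ and $F_1=\dots=F_J=0$. By compactness, a subsequence of these converges in every generation to a configuration of infinite depth. As $\eta\le1/J$ and $X$ is continuous, $X$ takes a constant value $x$ on~$S_\infty$.

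If $u\notin S_\infty$, there is $i$ with $u\in Q_i$ and $\rho(q_i,S_\infty)>Lr_i$. The approximating configurations eventually satisfy both $\rho(q_i,S_i)\ge Lr_i$ and $F_i=0$, whence $|X(u)-x|\ge\delta_i$. Thus $X^{-1}(x)=S_\infty$. The theorem follows from Lemma~\ref{tree} on letting $A\to\infty$.
\end{proof}

The proof of Proposition~\ref{key} takes three lemmas.

\begin{lemma}\label{norm}
$W_j(t,k)\ge(ckA2^j)^k$ for $1\le k\le2^j$.
\end{lemma}

\begin{proof}
Let $a=A2^j/k\ge A$ and $r_i=\eps_je^{-ia/2}$ for real $i\ge0$, so that $r_k=\eps_j^{3/2}$. Put $u_0=t$. For $i=1,\dots,k$ in turn, restrict $u_i$ to have distance at least $r_i$ from $u_0,\dots,u_{i-1}$ and to lie in one of the balls $\ball(u_l,r_{i/2}/3)$ with $0\le l\le i/2$. These balls are disjoint, and there are at least $i/2$ of them. As $\sum_ir_{i/2}\le\eps_j$, the resulting tuples belong to $\Omega_j(t,k)$.

The first restriction removes a set of measure at most $Cir_i^d$. By \eqref{int}, the integral of $\rho(u_i,\{u_0,\dots,u_{i-1}\})^{-d}$ over the permitted $u_i$ is therefore at least $ci^2a-Ci\ge ci^2a/2$. Now \eqref{add} gives $W_j(t,k)\ge(ca)^k(k!)^2$, which implies the claim.
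\end{proof}

\begin{lemma}\label{decouple}
Let $j\ge1$ and $P\subset U\subset T$, where $P$ is finite and each $t\in P$ has distance at least $\eps_{j-1}^{3/2}$ from all other points of~$U$. For $t\in P$ let $\Gamma_t\subset\ball(t,\eps_j)$ be a finite set containing~$t$, with $\sum_t(|\Gamma_t|-1)\le2^{j+1}$. Conditionally on $U$, the vector $(X(u)-X(t)\colon t\in P,\,u\in\Gamma_t\setminus\{t\})$ has density at most
$$(1+\eps_j^{\gamma/4})\prod_{t\in P}p(\Gamma_t).$$
\end{lemma}

\begin{proof}
Reveal the sets $\Gamma_t$ one at a time. When $\Gamma_t$ is revealed, all points conditioned on, apart from $t$, have distance at least $\eps_j^{3/4}/2$ from~$t$. By (C2), the conditional covariance matrix of the increments on $\Gamma_t$ is at least $1-C\eps_j^{\gamma/2}$ times the unconditional one. The density bound thus holds with the factor $(1-C\eps_j^{\gamma/2})^{-d2^j}\le1+\eps_j^{\gamma/4}$.
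\end{proof}

\begin{lemma}\label{pairs}
For every tree and all integers $j\ge0$ and $m\ge1$,
$$\iint\1\{\rho(S_j,S_j')\ge e^{-m}\}\,p(S_j\cup S_j')\,\Lambda_j(d\bS)\,\Lambda_j(d\bS')\le\min\big\{Cm^2e^{Cm/A},\,(Cm^2)^{b_m}\big\}.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{decouple} and the definition of $W_i$,
\begin{equation}\label{first}
\int p(S_j)\,d\Lambda_j\le\prod_{i\ge1}(1+\eps_i^{\gamma/4})\le2.
\end{equation}
So we fix $\bS$, integrate out the generations $i=j,j-1,\dots,0$ of $\bS'$, and bound the factor by which each step multiplies $\1\{\rho(S_j,S'_{i-1})\ge e^{-m}\}\,p(S_j\cup S'_{i-1})$. Here $S'_{-1}=\emptyset$.

Let $J\ge0$ be minimal with $\delta:=\eps_J^{3/2}\le e^{-m}$. Then $2^J\le m$, and $2^J\le2m/A$ if $J\ge1$. A generation $i>J$ contributes at most $1+\eps_i^{\gamma/4}$, by Lemma~\ref{decouple} with $P=S'_{i-1}$ and $U=S_j\cup P$.

Let $S_*=S_{J\wedge j}$. It has at most $2^J$ points, and every point of $S_j$ lies within $2\eps_{J+1}\le\delta/2$ of it. Consider a generation $1\le i\le J\wedge j$. For $t\in S'_{i-1}$ let $k_t$ be the number of points attached to $t$ in this generation, and let $n_t=|S_*\cap\ball(t,2\eps_i)|$. These balls are disjoint, so $\sum_tn_t\le2^J$. Also $\sum_tk_t\le2^i$.

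Add the new points one by one. Let $u$ be attached to $t$, and let $U$ be the set of points of $\bS'$ that precede~it. On the domain of integration $\rho(u,S_j\cup U)\ge\delta$, and hence
$$\rho(u,S_j\cup U)\ge\tfrac12\big(\rho(u,S_*\cup U)\vee\delta\big).$$
The point of $S_*\cup U$ nearest to $u$ lies in $\ball(t,2\eps_i)$, which contains at most $n_t+k_t$ points of this set. By \eqref{add} and \eqref{int}, integration over $u$ gives a factor of at most $C(n_t+k_t)A2^j\cdot2^{J-j}=C(n_t+k_t)A2^J$. By Lemma~\ref{norm}, generation $i$ contributes at most
\begin{equation}\label{factor}
\prod_{t\colon k_t\ge1}\Big(C\,2^{J-i}\,\frac{n_t+k_t}{k_t}\Big)^{k_t}.
\end{equation}
The same argument, with $e^{-m}$ in place of $\delta$, shows that generation zero contributes at most $Cm2^J\le Cm^2$.

Each bracket in \eqref{factor} is at most $Cm^2$, and $b_J\le b_m$. This proves the second bound. For the first, use $(y/k)^k\le e^y$ with $y=2^{i-J}(n_t+k_t)$. It bounds \eqref{factor} by $(C4^{J-i})^{2^i}\exp(2^{i+1})$. Since $\sum_{i\le J}2^i(J-i+1)\le C2^J$, the product over $1\le i\le J$ is at most $e^{Cm/A}$.
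\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Part (a) follows from \eqref{first} and (G3). As $\lambda$ has no atoms, $S_j$ and $S_j'$ are disjoint for almost all pairs of configurations, and their distance is at most one. Splitting according to $e^{-m}<\rho(S_j,S_j')\le e^{1-m}$, we obtain from \eqref{join} and Lemma~\ref{pairs} that, for $r\le1$,
\begin{equation}\label{near}
\iint\1\{\rho(S_j,S_j')\le r\}\,p(S_j,S_j')\,d\Lambda_j\,d\Lambda_j\le C\sum_{m\ge\log(1/r)}e^{-dm}m^2e^{Cm/A}\le Cr^{1/2}.
\end{equation}

Integrating out generation $j+1$ turns $\Pi_{j+1}$ into $\Pi_jR$. Here $R=R(\bS)\ge0$ is the integral of the product of those factors $\chi_\eta$ that belong to generation $j+1$. Marking the quantities that belong to $\bS'$ with a prime, we have
$$\E\big[(Z_{j+1}(F)-Z_j(F))^2\big]=\iint\E\big[FF'\,\Pi_j\Pi_j'\,(R-1)(R'-1)\big]\,d\Lambda_j\,d\Lambda_j.$$
A centred Gaussian density is maximal at zero. So $\E[\Pi_j\Pi_j']$ is at most $p(S_j,S_j')$, and it converges to this value as $\eta\downarrow0$.

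For pairs with $\rho(S_j,S_j')<\eps_j^{3/2}$ we use $(R-1)(R'-1)\le1+RR'$. By \eqref{near} at depths $j$ and $j+1$, these pairs contribute at most $C\eps_j^{3/4}$.

For the remaining pairs we may assume that $S_j$, $S_j'$ and $Q$ have mutual distances at least $\eps_j^{3/2}$, as otherwise $FF'=0$. Let $\mathcal G$ be generated by the increments on $S_j\cup S_j'\cup Q$, and let $\theta=\eps_{j+1}^{\gamma/4}=\eps_j^{\gamma/2}$. The variables $F,F',\Pi_j,\Pi_j'$ are $\mathcal G$-measurable. By Lemma~\ref{decouple}, each of $R$, $R'$ and $RR'$ has conditional expectation at most $1+\theta$. Therefore
$$\E[(R-1)(R'-1)\mid\mathcal G]\le\E[2+2\theta-R-R'\mid\mathcal G],$$
and the right hand side is \emph{nonnegative}. This allows us to drop the factor $FF'$, so that the integrand is at most
\begin{equation}\label{far}
\E\big[\Pi_j\Pi_j'\,(2+2\theta-R-R')\big].
\end{equation}
By (G3), $p(S_{j+1},S_j')$ is at least $p(S_j,S_j')$ times the product of $p(\Gamma)$ over the clusters $\Gamma$ that form $S_{j+1}$. Fatou's lemma and the definition of $W_{j+1}$ give $\liminf_{\eta\downarrow0}\E[\Pi_j\Pi_j'R]\ge p(S_j,S_j')$, and likewise for~$R'$. So \eqref{far} has upper limit at most $2\theta\,p(S_j,S_j')$. It is also bounded by $4p(S_j,S_j')$, which has integral at most $C$ by \eqref{near}. The reverse Fatou lemma shows that these pairs contribute at most $C\theta$ in the limit.
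\end{proof}

\section{Proof of the upper bound}

For $0<r\le\frac12$ and $m\ge0$ let $r^dV(t,r,m)$ be the volume of the $re^{-m}$-neighbourhood of $X(\ball(t,r))$. For Brownian motion this neighbourhood is a Wiener sausage, whose expected area is classical. We need the following bound for critical fields.

\begin{lemma}\label{sausage}
There is $C_0$ such that, for all $t\in T$, $0<r\le\frac12$ and $m\ge1$,
$$\E V(t,r,m)\le C_0/m\qquad\mbox{and}\qquad\prob\big(V(t,r,m)>C_0/m\big)\le Ce^{-cm}.$$
\end{lemma}

\begin{proof}
By (G1) we have $\E V(t,r,m)^2\le C$, so we may assume that $m$ is large. Let $v(m)=\sup_{t,r}\E V(t,r,m)$ and $r'=re^{-m/2}$. Take a maximal $r'$-separated set $P\subset\ball(t,r)$, which has at most $Ce^{dm/2}$ points. With $V_s=V(s,r',m/2)$,
\begin{equation}\label{split}
V(t,r,m)\le e^{-dm/2}\sum_{s\in P}V_s.
\end{equation}
By (C2) and (G2), $\operatorname{Cov}(V_s,V_{s'})\le Ce^{-\gamma m/4}$ if $\rho(s,s')\ge re^{-m/4}$. For each $s$ this excludes at most $Ce^{dm/4}$ points~$s'$. The right hand side of \eqref{split} therefore has variance at most $Ce^{-\gamma m/4}$, and its mean is at most $Cv(m/2)$. By Chebyshev's inequality it suffices to show that $mv(m)$ is bounded.

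Fix an integer $I$, and let $\ell=m/(8I)$ and $r_i=re^{-2i\ell}$ for $1\le i\le I$. The constants below do not depend on $I$, but $m$ has to be large in terms of~$I$. For $s\in P$ put
$$Y_i=r_i^{-d}\,\lambda\big\{u\colon r_i\le\rho(u,s)\le e^\ell r_i,\ |X(u)-X(s)|\le r_i\big\}.$$
By \eqref{int} we have $\E Y_i\ge c\ell$. By Lemma~\ref{lnd}, integrating twice over the same annulus,
$$\E Y_i^2\le C\iint\rho(u,s)^{-d}\,\big(\rho(u',\{s,u\})\vee r_i\big)^{-d}\,\lambda(du')\,\lambda(du)\le C\ell^2.$$
The Paley--Zygmund inequality gives $c_0>0$ with $\prob(Y_i\ge c_0\ell)\ge c_0$. By (C2) and (G2), the indicators of two of these events have covariance at most $Ce^{-\gamma\ell}$. Call $s$ \emph{bad} if none of them occurs. Chebyshev's inequality gives $\prob(s\mbox{ bad})\le C/I$. This event depends only on the increments on $\{s\}\cup\{u\colon\rho(u,s)\ge re^{-m/4}\}$, and so
$$\E[V_s;\,s\mbox{ bad}]\le(C/I)\,v(m/2)+Ce^{-\gamma m/4}.$$
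Moreover, by (G1), $\E[V_s;\,\operatorname{diam}X(\ball(s,r'))>re^{-m/4}]\le Ce^{-m/4}$.

For each $s$ of neither kind choose $i$ with $Y_i\ge c_0\ell$, and let $\Delta_s\subset\R^d$ be the ball with centre $X(s)$ and radius $2r_i$. It contains the $re^{-m}$-neighbourhood of $X(\ball(s,r'))$, and
$$\lambda\{u\in\ball(t,2r)\colon X(u)\in\Delta_s\}\ge c\ell\operatorname{vol}(\Delta_s).$$
By Vitali's covering lemma the union of these balls has volume at most $Cr^d/\ell$. Estimating the other pieces as in \eqref{split}, we get
$$v(m)\le CI/m+(C/I)\,v(m/2)+Ce^{-\gamma m/4}.$$
Choose $I\ge4C$. Then $mv(m)\le C'+\frac12\cdot\frac m2v(\frac m2)$ for all large $m$, and so $mv(m)$ is bounded.
\end{proof}

Fix a compact set $D\subset T$ and an integer $n$ with $\eps:=e^{-n}\le1/(4L)$. Let $P$ be a maximal $\eps$-separated subset of~$D$. For $m\ge1$ let $G$ be the event that $V(t,\eps,m)\le C_0/m$ for all $t\in P$. For $x\in\R^d$ let $N_x$ be the number of $t\in P$ such that $X(\ball(t,\eps))$ comes within distance $e^{-n-m}$ of~$x$. If $|y-x|\le e^{-n-m}$, then $X^{-1}(y)\cap D$ is covered by $N_x$ balls of radius~$\eps$.

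\begin{lemma}\label{visits}
There are constants $C_D$ and $C_1$, the latter independent of $D$, such that for all $x\in\R^d$ and all integers $k\ge1$,
$$\prob(G^c)\le C_De^{dn-cm}\qquad\mbox{and}\qquad\prob(G,\,N_x>C_1k)\le(C_Dn/m)^k.$$
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{sausage}. Call $t\in P$ \emph{successful} if it is counted in $N_x$ and $V(t,\eps,m)\le C_0/m$. If $C_1$ is large, (C1) shows that on $G\cap\{N_x>C_1k\}$ there are successful points $t_1,\dots,t_k$ such that $o,t_1,\dots,t_k$ have mutual distances at least $2L\eps$.

Fix a tuple with this separation and let $\rho_i=\rho(t_i,\{o,t_1,\dots,t_{i-1}\})\wedge1$. Condition on $\{o\}\cup\bigcup_{l<i}\ball(t_l,\eps)$ and on $\ball(t_i,\eps)$. As $X(o)=0$, this determines whether the earlier points are successful. It also determines $V(t_i,\eps,m)$. By Lemma~\ref{lnd} the conditional density of $X(t_i)$ is at most $C\rho_i^{-d}$, so $t_i$ is successful with conditional probability at most $C\eps^d\rho_i^{-d}/m$. By \eqref{int}, the sum of this bound over $t_i$ is at most $C_Din/m$.

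The expected number of separated ordered tuples of successful points is thus at most $k!\,(C_Dn/m)^k$. If there is one such tuple, there are at least $k!$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $m=Mn$, where the integer $M$ is so large that $C_D/M\le1/e$ and the bounds for $\prob(G^c)$ are summable in~$n$. Take a grid of at most $Ce^{d(M+2)n}$ points that comes within $e^{-n-m}$ of every point of norm at most $e^n$, and let $k=(d(M+2)+1)n$. By Lemma~\ref{visits} and the Borel--Cantelli lemma, almost surely for all large $n$ we have $N_x\le C_1k$ at every grid point. As $X(D)$ is bounded, this proves the claim for~$D$. Finally, exhaust $T$ by a sequence of balls.
\end{proof}

\section{Proof of the corollary}

(a) If the lower limit is zero, use the coverings from Theorem~\ref{upper}. For the converse, note that the rays of any tree form a sparse space if rays splitting at $j$ are given distance $\exp(-2^j)$. So by Theorem~\ref{lower} some level set is represented by the full binary tree. The uniform measure on the rays gives mass at most $C/\log(1/r)$ to each set of small diameter~$r$. The mass distribution principle shows that this level set has positive $\phi$-Hausdorff measure whenever $\phi(r)\ge c/\log(1/r)$ for small~$r$.
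\smallskip

(b) The packing premeasure of a set is the limit as $\delta\downarrow0$ of the supremum of $\sum_i\phi(r_i)$, taken over disjoint balls with centres in the set and radii $r_i\le\delta$. The packing measure is the infimum of the total premeasure of countable coverings. For a sparse set, the $i$th largest radius is at most $\delta\wedge e^{-i/C}$. If the integral converges, so does $\sum_i\phi(\delta\wedge e^{-i/C})$, and this sum tends to zero with~$\delta$. Now apply Theorem~\ref{upper}.

If the integral diverges, so does $\sum_j2^j\phi(\exp(-l2^j))$ for every~$l$. Choose $j_1<j_2<\cdots$ such that the sum over $j_l<j\le j_{l+1}$ exceeds~$l$. Construct a tree in which one vertex $w_j$ of generation $j$ has $2^j+1$ children and all others have one child. For $j_l<j<j_{l+1}$ let $w_j$ be a child of $w_{j-1}$. Choose the vertices $w_{j_l}$ so that every vertex has infinitely many of them as descendants. This tree represents a level set.

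By Baire's theorem, every countable covering of this level set has a member that is dense among the rays through some vertex. Let $l$ be large and such that $w_{j_l}$ descends from this vertex. For each $j_l<j\le j_{l+1}$ take $2^{j-1}$ children of $w_{j-1}$ other than $w_j$, and through each of them pick a ray in the dense member. Give this ray the radius $\exp(-l2^j)$. Rays picked in generations $j\le j'$ split at~$j$, so for large $l$ the resulting balls are disjoint. The sum of $\phi$ over their radii is at least $l/2$. Hence the member has infinite premeasure.
\smallskip

(c) Number the bounded complementary intervals of the set by $i=1,2,\dots$, and map a point $t$ of the set to the sum of $2^{-i}$ over the intervals to the left of~$t$. This map is continuous and strictly increasing. For every $i$ its image is covered by $i+1$ intervals of length $2^{-i}$, so Theorem~\ref{lower} applies to the image. \qed

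\section{Proof of the hitting criterion}

Suppose first that $\mu$ satisfies \eqref{energy}, and let $h(r)$ be the supremum of the masses that $\mu$ gives to balls of radius~$r$. Then $h(e^{-m})$ decays faster than every power of~$m$. We can therefore choose a tree without isolated rays whose generation sizes $b_m$ tend to infinity so slowly that
$$\sum_mh(e^{1-m})\,(Cm^2)^{b_m}<\infty,$$
with $C$ from Lemma~\ref{pairs}. Choose $D$ and $A$ in Section~3 so that all configurations keep a positive distance from~$o$. Let $f=\mu*\chi_\eta$ and $Z=Z_j(f(X(s_0)))$.

Conditionally on $S_j$, the variance of each coordinate of $X(s_0)=X(s_0)-X(o)$ is bounded above and, by Lemma~\ref{lnd} at $o$, bounded below. As $E$ is bounded, Fatou's lemma and Proposition~\ref{key}(a) give $\liminf_{\eta\downarrow0}\E Z\ge c\int p(S_j)\,d\Lambda_j\ge c$.

For two configurations put $\Delta=X(s_0')-X(s_0)$. Conditionally on $S_j\cup S_j'$, the density of $X(s_0)$ is bounded, again by Lemma~\ref{lnd} at~$o$. So the conditional expectation of $f(X(s_0))f(X(s_0'))$ is at most $C\int f(x)f(x+\Delta)\,dx$. Now condition only on $S_j$ and on $S_j'$. Then $\Delta$ is Gaussian with covariance $\sigma^2\,\mathrm{Id}$, as in \eqref{join}. The integral of $f$ over any ball of radius $\sigma$ is at most $h(\sigma)$, so $f(x+\Delta)$ has conditional expectation at most $C\sigma^{-d}h(\sigma)$. Using \eqref{join} and Lemma~\ref{pairs} we get
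$$\E Z^2\le C\iint h\big(\rho(S_j,S_j')\big)\,p(S_j\cup S_j')\,d\Lambda_j\,d\Lambda_j\le C,$$
uniformly in $j$ and~$\eta$. Hence $\prob(Z>0)\ge c$ for a suitable $\eta\le1/j$, and with positive probability this event occurs for infinitely many~$j$. The compactness argument in Step~3 of Section~3 then yields a configuration of infinite depth such that $X$ takes a constant value in $E$ on the uncountable set $S_\infty$.
\smallskip

For the converse we use coverings by dyadic cubes of side $2^{-l}$, $l\ge1$. Given a positive function $g$ of $l$, the \emph{$g$-weight} of a family of cubes is the sum of the corresponding values $g(l)$. Let $g_k(l)=l^{-k}$, and call a set \emph{$k$-null} if it has coverings of arbitrarily small $g_k$-weight. Call a set \emph{negligible} if it is a countable union of sets, each of which is $k$-null for some~$k$.

By Lemma~\ref{visits}, for fixed $D$, $n$ and $k$, the probability that a cube of side $2^{-l}$ contains a point $y$ such that $X^{-1}(y)\cap D$ cannot be covered by $C_1k$ balls of radius $e^{-n}$ is $O(l^{-k})$. Almost surely, a given $k$-null set therefore contains no such point. Letting $n\to\infty$ and $D\uparrow T$, we see that each of its points has at most $C_1k$ preimages. The following lemma thus completes the proof of Theorem~\ref{polar}.

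\begin{lemma}
A compact set $E$ that is not negligible carries a probability measure satisfying \eqref{energy}.
\end{lemma}

\begin{proof}
Let $w(g)$ be the infimum of the $g$-weights of families that cover $E$ up to a negligible set. By assumption $w(g_1)>0$. Fix $0<a<w(g_1)$. We claim that, if $g\ge g_k$ and $w(g)>a$, then $w(g\wedge ig_k)>a$ for some integer $i\ge1$.

Otherwise there are families $\mathcal C_i$ of cubes meeting $E$, with $(g\wedge ig_k)$-weight at most $a+1/i$, which all cover $E$ up to one negligible set~$E_0$. Pass to a subsequence along which every cube is either eventually in $\mathcal C_i$ or eventually not in~$\mathcal C_i$. By Fatou's lemma, the family $\mathcal C$ of cubes of the first kind has $g$-weight at most~$a$. Let $E_1$ be the part of $E\setminus E_0$ not covered by~$\mathcal C$. For any $l$, and $i$ large in the subsequence, $E_1$ is covered by the cubes of $\mathcal C_i$ with side less than $2^{-l}$. These have $g_{k+1}$-weight at most $(a+1)/l$. So $E_1$ is $(k+1)$-null and $w(g)\le a$, a contradiction.

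By induction there are constants $M_k\ge1$ such that $G_k=\min_{i\le k}M_ig_i$ satisfies $w(G_k)>a$ for every~$k$. In particular, every covering of $E$ has $G_k$-weight at least~$a$. Frostman's lemma, see Carleson~(1967), Section~II, then gives a probability measure on $E$ under which balls of radius $2^{-l}$ have mass at most $CG_k(l)/a$, with $C$ depending only on~$d$. Under a weak limit point of these measures, balls of radius $2^{-l}$ have mass $O(l^{-k})$ for every~$k$. This implies \eqref{energy}.
\end{proof}

\section{Proof of the Lipschitz threshold}

In this section $X=B$ and distances between times are Euclidean. For a finite set $S$, the density $p(S)$ is the product of $(2\pi u)^{-1}$ over the spacings $u$ between consecutive points.

\emph{Suppose that $\kappa<1$.} After rescaling and adding a rapidly convergent sequence, we may assume that $K$ is an infinite subset of $[0,1]$. It has Lebesgue measure zero. Let $g_1\ge g_2\ge\cdots$ be the lengths of its bounded complementary intervals, which we call gaps. For $s\in[0,1]$ and $u_i\in[g_i,2g_i]$ define $f(t)=s+\sum u_i$ for $t\in K$, summing over the gaps to the left of~$t$. Each such $f$ is increasing and bi-Lipschitz, with values in $[0,3]$.

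Let $S$ be the image of $K$ when the sum is restricted to $i\le n$. Its spacings are $u_1,\dots,u_n$, in some order. Put $d\Lambda=ds\prod_{i\le n}(2\pi\,du_i/\log2)$, so that $\int p(S)\,d\Lambda=1$. Let $Z$ be the $\Lambda$-integral of the product of $\chi_\eta(B_t-B_{t'})$ over consecutive points $t',t$ of~$S$. Then $\E Z\to1$ as $\eta\downarrow0$, and by \eqref{join},
\begin{equation}\label{lipsecond}
\E Z^2\le2\pi\iint\operatorname{dist}(S,S')\,p(S\cup S')\,d\Lambda\,d\Lambda.
\end{equation}

Fix $S$ and $\eps\le1$, let $N=N(K,\eps/2)$, and consider those $S'$ with $\operatorname{dist}(S,S')\ge\eps$. The spacings with $g_i\ge\eps$ cut each of $S$ and $S'$ into $k\le N$ blocks. The other spacings are shorter than $2\eps$ and contain no point of the other set. So the convex hulls of the $2k$ blocks have mutual distances at least~$\eps$. The blocks of $S'$ have total width at most $2\sum_{g_i<\eps}g_i\le6\eps N$.

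Fix one of the at most $4^k$ ways of interlacing the blocks, and fix the spacings within the blocks of~$S'$. The left endpoints of these blocks may replace the remaining variables, with Jacobian one. Insert the blocks into $S$ from left to right. A block $\Gamma$ of width $w$, at distances $a$ and $b$ from its current neighbours, multiplies $p$ by
$$p(\Gamma)\,\frac{a+b+w}{2\pi ab}\le p(\Gamma)\,e^{w/(2\eps)}\Big(\frac1a+\frac1b\Big),$$
where a missing neighbour is at infinite distance. The neighbours are determined by the interlacing, so $1/a+1/b$ has integral at most $2\log(3/\eps)$ over the position of~$\Gamma$. The factors $p(\Gamma)$ integrate to one over the internal spacings. Hence, for $\kappa<\kappa'<1$,
$$\iint\1\{\operatorname{dist}(S,S')\ge\eps\}\,p(S\cup S')\,d\Lambda\,d\Lambda\le\big(C\log(3/\eps)\big)^N\le C'\eps^{-\kappa'}.$$
Summing over dyadic $\eps$ shows that \eqref{lipsecond} is bounded uniformly in $n$ and~$\eta$. So $\prob(Z>0)\ge c$ for a suitable $\eta\le n^{-2}$. By compactness, with probability at least $c$ there is a map $f$ as above such that $B\circ f$ is constant. This event depends only on the increments on $[0,3]$. By independence, its analogue occurs almost surely on one of the intervals $[3l,3l+3]$.
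\smallskip

\emph{Suppose that $\kappa>1$}, and fix $1<\kappa'<\kappa$. There are arbitrarily small $\eps$ for which $K$ contains points $z_0<\dots<z_k$ with spacings $d_i=z_i-z_{i-1}\ge\eps$, where $k=\lceil\kappa'\log(1/\eps)/\log\log(1/\eps)\rceil$. Almost surely $B$ does not return to its starting point. It therefore suffices to exclude, for each integer $M$, increasing maps $f\colon K\to[1/M,M]$ with bi-Lipschitz constant $M$ for which $B\circ f$ is a constant of modulus at most~$M$. Constants may now depend on~$M$.

Put $d_0=1$, $d_{k+1}=d_k$ and $\ell_i=(d_i\wedge d_{i+1})/(4M)$. Let $I_i$ be an interval of the grid $\ell_i\mathbb Z$ containing $f(z_i)$, and let $I_{-1}=\{0\}$. Then $I_i$ follows $I_{i-1}$ at a distance between $d_i/(2M)$ and $Md_i$. Given $I_{i-1}$, this leaves at most $Cd_i/\ell_i$ possibilities for~$I_i$.

Let $\delta=e^{-k}\sqrt{\eps/(4M)}$, and fix $x\in\R^2$ and one such sequence of intervals. By Lemma~\ref{sausage} and scaling, the $\delta$-neighbourhood of $B(I_i)$ has expected area at most $C\ell_i/k$. Given the path up to the end of $I_{i-1}$ and the increments on $I_i$, the position at the start of $I_i$ has density at most $C/d_i$. So, given the path up to the end of $I_{i-1}$, the set $B(I_i)$ comes within $\delta$ of $x$ with probability at most $C\ell_i/(d_ik)$. Summing over the sequences of intervals, and over $x$ in a grid of $C\delta^{-2}$ points, bounds the probability that $f$ exists by
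$$C\delta^{-2}(C/k)^{k+1}\le\eps^{-1}(C'/k)^k=\eps^{\kappa'-1+o(1)}.$$
This tends to zero, and Theorem~\ref{lip} is proved. \qed

\section{Outlook}

Theorem~\ref{lip} leaves the case $\kappa=1$ open. Enlarging the Lipschitz constant gains a constant factor for every gap, and so we expect that an exact criterion in terms of the gap lengths exists. We also conjecture that the classification in Theorems~\ref{lower} and~\ref{upper} holds for the symmetric Cauchy process on the line, after taking closures of level sets, and for the two-parameter Brownian sheet in $\R^4$ away from the axes. The first process is not Gaussian and the second violates (C2), so neither is covered by our proofs.

\end{document}
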